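\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{assum*}{Assumptions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ov}{\overline}
\numberwithin{equation}{section}

\begin{document}
\title{The trimmed Anderson model with finite components: localisation and absolutely continuous spectrum at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random Schr\"odinger operators on $\Z^d$ whose random potential lives on a periodic sublattice with finite complementary components. For potentials of one sign, we find the exact condition for localisation at strong disorder, proving a conjecture of Elgart and Sodin in this case. We then disprove the general conjecture: in high dimension, an operator satisfying its hypotheses can have absolutely continuous spectrum at arbitrarily strong disorder.
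\end{abstract}

\section{Introduction}

In this paper we take up a question of Elgart and Sodin \cite{ES} on operators whose randomness does not cover the lattice. Let
\[ H(g)=-\Delta+V_0+gV \]
act on $\ell^2(\Z^d)$. Here $V_0$ is deterministic, and $V$ has independent entries with distribution $\mu$ on a set $\Gamma\subset\Z^d$ and vanishes elsewhere. This is the $\Gamma$-trimmed Anderson model of \cite{EK}.

For $\Gamma=\Z^d$, localisation at large $g$ goes back to Fr\"ohlich and Spencer \cite{FS} and to Aizenman and Molchanov \cite{AM}. For proper sublattices, it was proved at the bottom of the spectrum by Rojas-Molina \cite{RM} and by Elgart and Klein \cite{EK}. At other energies there is an evident obstruction: a solution of
\begin{equation}\label{eq:ev} H(0)\psi=\lambda\psi,\qquad \psi|_\Gamma=0 \end{equation}
does not feel the disorder. We ask whether this is the only obstruction. We work under the following
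\begin{assum*}\hfill
\begin{enumerate}
\item[{\bf Inv)}] $\Gamma$ and $V_0$ are invariant under a subgroup of finite index in $\Z^d$.
\item[{\bf Reg)}] For some $\alpha>0$, $\mu[t-\epsilon,t+\epsilon]\le C\epsilon^\alpha$ for all $t,\epsilon$, and $\int|t|^\alpha d\mu<\infty$.
\item[{\bf Fin)}] The connected components of $\Gamma^c$ are finite.
\end{enumerate}
\end{assum*}

\subsection{Anderson localisation}

Let $G_z=(H(g)-z)^{-1}$. As in \cite{ES}, localisation at $\lambda$ means that
\begin{equation}\label{eq:fm}
\sup_{\epsilon>0}\sup_x\sum_y\E|G_{\lambda+i\epsilon}(x,y)|^se^{\eta\|x-y\|}<\infty
\end{equation}
for some $0<s<1$ and $\eta>0$. Let $H_\Gamma$ be the restriction of $H(0)$ to $\Gamma^c$. Theorems 1 and 2 of \cite{ES} give \eqref{eq:fm} for large $g$ if $\lambda\notin\sigma(H_\Gamma)$, or if the components of $\Gamma^c$ are at distance at least $3$ from each other. Conjecture 1.2 of \cite{ES} proposes a common generalisation: under the Assumptions, \eqref{eq:fm} should hold for large $g$ whenever \eqref{eq:ev} has no non-trivial formal solution.

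For potentials of one sign we prove more, since only bounded solutions matter.

\begin{thm}\label{thm:loc}
Suppose $\mu$ is supported on $[0,\infty)$ or on $(-\infty,0]$, and let $\lambda\in\R$. If \eqref{eq:ev} has no non-trivial bounded solution, then \eqref{eq:fm} holds for all sufficiently large $g$. Otherwise \eqref{eq:fm} fails for every $g$.
\end{thm}

The proof appears in Section~\ref{s:loc}.

\subsection{Delocalisation}

Our main result is that the conjecture is false in general.

\begin{thm}\label{thm:deloc}
Let $\mu$ be the standard Cauchy distribution. For every sufficiently large $d$ there exist $\Gamma$ and $V_0$ satisfying the Assumptions, and $c,g_0>0$, such that:
\begin{enumerate}
\item for no $\lambda$ does \eqref{eq:ev} have a non-trivial formal solution;
\item for every $g\ge g_0$ and $|\lambda|\le c/g$, \eqref{eq:fm} fails for all $s$ and $\eta$;
\item for every $g\ge g_0$, almost surely $[-c/g,c/g]\subset\sigma_{\rm ac}(H(g))$.
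\end{enumerate}
\end{thm}

The earlier results on the breakup of localisation rest on solutions of \eqref{eq:ev}. Under {\bf Fin)}, Theorem 3 of \cite{ES} gives divergent moments at special energies. Kirsch and Krishna \cite{KK} found absolutely continuous spectrum when $\Gamma^c$ has infinite components, and Hislop, Kirsch and Krishna \cite{HKK} proved lower bounds on transport. In Theorem~\ref{thm:deloc} every solution feels the disorder.

The dimension we need is very large, and the Cauchy law is used essentially. We do not decide the conjecture for sign-changing potentials in low dimension.

\subsection{Method of proof}

Absolutely continuous spectrum at weak disorder, for $\Gamma=\Z^d$, $d\ge3$ and uniform $\mu$, is the subject of a recent OpenAI preprint \cite{O1}. That result does not apply here, and we do not use it. We share with \cite{O1} the plan of replacing the potential by absorption, revealing it gradually, and following an associated Dirichlet form. The language of ports, and the identity \eqref{eq:energy}, appear in the companion preprint \cite{O2}. Cauchy averaging goes back to Lloyd \cite{Ll}, and the procedure resembles the randomised Gaussian elimination of Kyng and Sachdeva \cite{KS}.

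Revealing one value of $V$ eliminates a vertex from an electrical network, up to a martingale error. We reveal faster at the places where the network degenerates, which keeps the error small (Section~\ref{s:thin}). The rule for doing so is Lipschitz in the potential. In high dimension, concentration and translation invariance then exclude cheap cuts, so the network stays connected at all scales (Section~\ref{s:core}). Section~\ref{s:deloc} realises the initial network by a trimmed operator.

\section{Preliminaries}

\subsection{Notation}

We write $\|x\|$ for the $\ell^1$ norm on $\Z^d$, and $\|\cdot\|_{\tr}$, $\|\cdot\|_{\rm HS}$ for the trace and Hilbert--Schmidt norms. The symbols $\sigma_x,\sigma_A$ denote independent uniform signs. The constants $C,c>0$ may change from line to line.

\subsection{Properties of the scattering matrix}

Let $S$ be a symmetric unitary matrix indexed by a finite set $X$ of \emph{ports}. The matrix $Q_{xy}=|S_{xy}|^2$ is symmetric and stochastic. Let $\hat Q$ be its off-diagonal part, and put
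\[ \pi_x=1-Q_{xx},\quad P_{xy}=\hat Q_{xy}/\pi_x,\quad \cE(f)=\langle f,(1-Q)f\rangle,\quad Q(A)=\sum_{x,y\in A}Q_{xy}, \]
with $P_{xy}=0$ if $\pi_x=0$. For a partition $\cP$ of $X$, let $\cut(\cP)=\sum_{A\in\cP}\cE(1_A)$. This is the total weight of the ordered pairs separated by $\cP$, so it is subadditive under common refinement.

To \emph{close} the port $k$ with phase $z$, $|z|=1$, is to impose $a_k=zb_k$ in the relation $b=Sa$. The result is the symmetric unitary matrix
\begin{equation}\label{eq:close}
S'_{xy}=S_{xy}+wS_{xk}S_{ky}\quad(x,y\ne k),\qquad w=\frac z{1-zS_{kk}},
\end{equation}
where we set $w=0$ if $\pi_k=0$. The order of several closings is immaterial. Our phases are independent and uniform, so for $\pi_k>0$
\[ \E w=0,\qquad \E|w|^2=1/\pi_k,\qquad |w|\le2/\pi_k. \]

Let $u=(S_{xk})_{x\ne k}$, and let $S_0$ be $S$ with row and column $k$ deleted. For $\pi_k>0$, let $\Pi$ be the projection onto $u^\perp$. For real functions $f,f'$ put
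\[ \zeta_k(f,f')=\sum_{x,y\ne k}f_xu_xT_{xy}u_yf'_y,\qquad T=\Pi^\top S_0^*\,\Pi,\quad\|T\|\le1. \]
If $f_k=Pf(k)$, the energy after closing is
\begin{equation}\label{eq:energy} \cE'(f)=\cE(f)-2\Re\big(w\,\zeta_k(f,f)\big). \end{equation}
Indeed, subtracting a constant we may assume $f_k=0$, so that $u^*fu=0$. It remains to expand $\cE'(f)=\tr f^2-\tr(fS'fS'^*)$.

To compare matrices with different sets of open ports, we retain each closed port as a decoupled one, with diagonal entry $1$.

\begin{lemma}\label{l:lip}
{\rm(a)} Changing the state of one port (open, or closed with a given phase) changes $S$ by at most $4$ in trace norm.

{\rm(b)} If $S$ is replaced by $\tilde S$, then $Q$ changes in trace norm, and $\cut(\cP)$ in absolute value, by at most $2\|S-\tilde S\|_{\tr}$.

{\rm(c)} Close the same ports of $S$ and $\tilde S$ with the same random phases. For every integer $J\ge1$, the mean trace distance between the results is at most $CJ^2\|S-\tilde S\|_{\tr}+2|X|J^{-1/2}$.
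\end{lemma}

\begin{proof}
(a) Close this port last. By \eqref{eq:close}, the difference has rank at most two.

(b) Entrywise multiplication by a contraction does not increase the trace norm, as one checks on matrices of rank one. Also $\cut(\cP)=|X|-\|S_\cP\|_{\rm HS}^2$, where the block diagonal part $S_\cP$ is a contraction.

(c) Let the index $2$ refer to the closed ports, and let $Z$ be the diagonal matrix of phases. The result is $S_{11}+\sum_{j\ge0}a_j$, where $a_j=S_{12}Z(S_{22}Z)^jS_{21}$. Put $b_j=\|(S_{22}Z)^jS_{21}\|_{\rm HS}^2$. Unitarity gives $\|a_j\|^2_{\rm HS}=b_j-b_{j+1}$ and $\sum b_j\le|X|$. The $a_j$ have distinct degrees in $Z$, so they are orthogonal in the mean. Hence $\E\|\sum_{j\ge J}a_j\|_{\rm HS}^2\le|X|/J$. The terms with $j<J$ are products of at most $J+1$ blocks of $S$.
\end{proof}

\subsection{Auxiliary estimates}

We use the following known facts.

\smallskip\noindent{\bf F1} \cite[Lemmas 2.1, 2.2]{ES}. Let $s$ be small. For $x,y\in\Gamma$, the mean of $|gG_z(x,y)|^{4s}$ over $V(x),V(y)$ is at most $C$. Every fractional-linear function $f$ satisfies $\|f\|_{L^{4s}(\mu)}\le C\|f\|_{L^s(\mu)}$. By Minkowski's inequality, the same holds for functions of two variables which are fractional-linear in each.

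\smallskip\noindent{\bf F2} (uniform smoothness \cite{BCL}). If $r\ge2$, $a\in\ell^r$ and $b$ is a centred random vector, then $\E\|a+b\|_r^2\le\|a\|_r^2+(r-1)\E\|b\|_r^2$.

\smallskip\noindent{\bf F3} (bounded differences \cite[Ch.~6]{BLM}). If $Z$ is $L$-Lipschitz in the Hamming metric on $N$ independent variables, then $\log\E e^{a(Z-\E Z)}\le a^2NL^2/8$.

\smallskip\noindent{\bf F4} (symmetrisation and contraction \cite[Ch.~11]{BLM}). Let $\chi_x$ be independent Bernoulli variables of mean $q$. For any class of functions $|\psi|\le3$,
\[ \E\sup_\psi\sum_x(\chi_x-q)\psi(x)^2\le C\,\E\sup_\psi\Big|\sum_x\sigma_x\psi(x)\Big|. \]

\section{Localisation}\label{s:loc}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
A bounded solution of \eqref{eq:ev} satisfies $\psi=-i\epsilon G_{\lambda+i\epsilon}\psi$. If \eqref{eq:fm} holds, then $|\psi(x)|^s\le C\epsilon^s$, so $\psi=0$. This proves the second assertion. For the first one we take $V\ge0$; the other sign is treated identically.

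\smallskip\noindent\emph{Reduction to $\Gamma$.} Let $B$ be the restriction of $1_\Gamma H(0)$ to $\ker(H_\Gamma-\lambda)$. Its Floquet fibres are injective by hypothesis, so $\sigma(BB^*)\subset\{0\}\cup[c,C]$. Taking the Schur complement, we find on $\ell^2(\Gamma)$
\[ \cR:=g1_\Gamma G_{\lambda+i\epsilon}1_\Gamma=(V+A-iN)^{-1},\qquad N=(\epsilon+BB^*/\epsilon)/g. \]
Here $A$ has bounded range and entries $O(1/g)$, uniformly in $\epsilon$.

The unitary $U=(1+iN)(1-iN)^{-1}$ is a function of $BB^*$ which is analytic and uniformly bounded on a fixed neighbourhood of $[c,C]$. By contour integration and the Combes--Thomas estimate, its kernel decays exponentially, uniformly in $g$ and $\epsilon$. Let $\cR^\Lambda$ be $\cR$ with $V$ replaced by $1$ outside $\Lambda$. For large $g$, a Neumann series gives uniform exponential decay for $\cR^\varnothing$ as well.

\smallskip\noindent\emph{An estimate at one scale.} Fix $x\in\Gamma$, and let $\Lambda=\{y\in\Gamma:\|y-x\|\le L\}$. We claim that, for large $L$ and $g\ge g_0(L)$,
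\begin{equation}\label{eq:onescale}
\sum_{y\notin\Lambda}a(y)e^{\|x-y\|/L}\le L^{-d-1},\qquad a(y):=\E|\cR^\Lambda(x,y)|^s.
\end{equation}
Call $y\in\Lambda$ exceptional if $V(y)\notin[L^{-1/4},L^{1/4}]$. By {\bf Reg)} and a union bound, outside an event of probability $L^{-10d}$ we have $L^{-C}\le V\le L^C$ on $\Lambda$, and every ball of radius $L^c$ contains at most $C$ exceptional sites. Assume this, with $c<1/2$, and set $V=1$ off $\Lambda$.

Give length $0$ to the edges within distance $\log^2L$ of an exceptional site, and length $L^{-1/2}$ to the others. The resulting distance from $x$ to $y$ is at least $\|x-y\|/(2\sqrt L)-1$. Let $\vartheta(y)$ be this distance, truncated at an arbitrary height.

Put $u=\cR^\Lambda\delta_x$ and $h=iNu=Vu+Au-\delta_x$. Then $U(u-h)=u+h$, whence
\[ 4\Re\langle e^{2\vartheta}u,h\rangle=\langle u+h,[e^{2\vartheta},U](u-h)\rangle. \]
Let $E=\|V^{1/2}e^\vartheta u\|$ and $m=V^{1/2}+V^{-1/2}$. For large $g$, the left side is at least $2E^2-L^CE$, and $\|m^{-1}e^\vartheta(u\pm h)\|\le2E+1$. The kernel $m_ym_{y'}U_{yy'}\sinh(\vartheta_y-\vartheta_{y'})$ has norm $O(L^{-1/4})$ by the Schur test, since its entries with an exceptional index vanish for $\|y-y'\|\le\log^2L$. Hence $E\le L^C$, and
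\[ |u(y)|\le L^Ce^{-\|x-y\|/(2\sqrt L)}. \]
On the discarded event we use the Cauchy--Schwarz inequality and the bound $\E|\cR^\Lambda(x,y)|^{2s}\le CL^de^{-c\operatorname{dist}(y,\Lambda)}$. This bound follows from F1 and $\cR^\Lambda=\cR^\varnothing-\cR^\Lambda(V-1)1_\Lambda\cR^\varnothing$. Thus \eqref{eq:onescale} holds.

\smallskip\noindent\emph{Iteration.} We resample, as in \cite{AENSS}. Let $\cR'$ be $\cR$ with $V|_\Lambda$ replaced by an independent copy $V'$. Then
\[ \cR=\cR^\Lambda-\cR^\Lambda(V-1)1_{\Lambda^c}\big(\cR'+\cR(V'-V)1_\Lambda\cR'\big). \]
In the term with intermediate sites $v\notin\Lambda$ and $v'\in\Lambda$, integrate first over $V(v),V(v'),V'(v')$, using H\"older's inequality and F1. Since $\cR^\Lambda$ and $\cR'$ are independent, $\tau(x,y)=\E|\cR(x,y)|^s$ satisfies
\[ \tau(x,y)\le a(y)+C\sum_{v\notin\Lambda}a(v)\Big(\tau(v,y)+\sum_{v'\in\Lambda}\tau(v',y)\Big). \]
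The quantity $\chi=\sup_x\sum_y\tau(x,y)e^{\min(\|x-y\|,n)/L}$ is finite for $\epsilon>0$. By \eqref{eq:onescale}, $\chi\le CL^d+C\chi/L$. So $\chi$ is bounded uniformly in $n$ and $\epsilon$.

\smallskip\noindent\emph{The sites of $\Gamma^c$.} For large $g$ we have $\lambda\notin\sigma(H(0)+g1_\Gamma)$. Indeed, the restriction $u$ of a Bloch solution to $\Gamma$ satisfies $B^*u=0$ and $(1+A)u\in\operatorname{Ran}B$, so $u=0$, which the hypothesis excludes. Thus the resolvent $G'$ of this operator decays exponentially, uniformly in $\epsilon$. With $W=g(V-1)1_\Gamma$ we have $G=G'-G'WG'+G'WGWG'$. H\"older's inequality now gives \eqref{eq:fm} with exponent $s/3$.
\end{proof}

\section{Thinning estimates}\label{s:thin}

\subsection{The network}\label{s:net}

Let $2D-1$ be a prime congruent to $1$ modulo $4$. By Paley's construction \cite{Pa}, there is a symmetric orthogonal matrix $O$, indexed by $a\in\{\pm1,\dots,\pm D\}$, with zero diagonal and other entries $\pm(2D-1)^{-1/2}$. Let $m\ge4D$ be a power of $4$. There are $m/2+1$ mutually unbiased bases of $\R^m$ \cite{CCKS}. Hence there are orthogonal matrices $U_a$ such that $U_aU_b^\top$ has entries $\pm m^{-1/2}$ for $a\ne b$. Put
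\[ W_a=\frac1{\sqrt2}\binom{U_a}{\operatorname{sgn}(a)U_a}. \]
The isometries $W_a$ and $W_{-a}$ have complementary orthogonal ranges in $\R^{2m}$.

The \emph{cells} are the points of a large torus $(\Z/L\Z)^d$, $d\ge D$. For $i\le D$, the wall between $v$ and $v+e_i$ is face $i$ of $v$ and face $-i$ of $v+e_i$. It carries $2m$ \emph{main ports}, which we assign to $v$. Let $S^\circ$ have the block $O_{ab}W_aW_b^\top$ between faces $a$ and $b$ of each cell, and no other entries. It is orthogonally equivalent to a direct sum of copies of $O$, so it is symmetric and unitary. For ports on distinct faces of a cell,
\begin{equation}\label{eq:flat} |S^\circ_{xy}|^2=\frac1{4m(2D-1)}. \end{equation}

\begin{prop}\label{p:net}
There exist $D$ and $m$ with the following property. For any $d\ge D$ and $m'\ge0$ there is $\delta>0$ such that the following holds. Add $m'$ auxiliary ports to each cell. Let $S$ be a translation invariant symmetric unitary matrix on all the ports, whose compression to the main ports is within $\delta$ of $S^\circ$ in norm. Let $\pi_x^\rho$ be the value of $\pi_x$ after closing all the other ports in the cells within distance $\rho$ of the cell of $x$. Then
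\[ \max_{x\ {\rm main}}\E\pi_x^\rho\ge1/4 \]
for every $\rho$, provided that $L$ is a multiple of an integer $L_\rho$ independent of $S$.
\end{prop}

The proof occupies this section and the next one.

\subsection{The process}

Set $\theta=1/20$ and $r=2+2\theta$. The other constants are chosen in this order: small absolute constants $\beta$ and $\kappa$; then $D\ge8+320/\kappa$; then large $K$, $t_0$ and $m$; finally $\delta$. Put
\[ t_n=(1+\kappa)^nt_0,\qquad\tau_n=e^{-t_n/4},\qquad\varrho_n=e^{-12t_n}. \]

Close the auxiliary ports, and start at time $t_0$ with the main ports open and unmarked. Unmarked ports are closed at rate $1$, and marked ports at rate $2$. More precisely, each port has an independent exponential clock of mean one, and is closed when its integrated rate reaches the value of the clock. Let $X_t$ be the set of open ports, and $S_t$ the matrix, at time $t$.

Marks are assigned at the times $t_n$ and are never removed. At time $t_n$ let
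\[ R=\big(1+t_n^5(1-Q)\big)^{-1},\qquad\varphi_x=\sum_y(R_{xy}-\varrho_n)_+, \]
\[ \mathrm{sc}_x=\max\Big\{\tau_n^{-1}\|(\hat Q_{x\cdot}-\varrho_n)_+\|_{1+\theta},\ Q_{xx}/\beta,\ \varphi_x/\beta\Big\}. \]
Note that $R$ is symmetric and stochastic. The three terms detect large entries, strong reflection, and confinement of the $Q$-chain to a small set. Each open port is marked, independently, with probability $\min(1,(\mathrm{sc}_x-1)_+)$.

Let $\xi_x=\|\hat Q_{x\cdot}\|_{1+\theta}$. Since $\varrho_n^{\theta/(1+\theta)}\le\tau_n$, a port left unmarked at time $t_n$ satisfies
\begin{equation}\label{eq:unm} \xi_x\le3\tau_n,\qquad Q_{xx}\le2\beta,\qquad\varphi_x\le2\beta. \end{equation}

Put $\nu_t=e^{t_0-t}|X_{t_0}|$, so that $\E|X_t|\le\nu_t$. For a quantity $Z$ observed at time $t$ we write $\ov Z=\E Z/\nu_t$. Let $\Xi_t=\sum_{x\in X_t}\xi_x$. The mean of $S_{t_0}$ is the compression of $S$, and $S_{t_0}$, $S^\circ$ are unitary. Therefore
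\begin{equation}\label{eq:init}
\ov{\|S_{t_0}-S^\circ\|_{\rm HS}^2}\le2\delta,\qquad\ov{\Xi_{t_0}}\le2m^{-1/21}+4\delta\le e^{-4t_0}.
\end{equation}

Finally, let $\ell_0=2$ and $\ell_{n+1}=b_n\ell_n$, where $b_n=\lceil e^{\kappa t_n/8}\rceil$. Let $\cB_n$ be the nested grids of \emph{blocks} of side $\ell_n$ in the first $D$ directions and side $1$ in the others. We assume that $L$ is a multiple of every $\ell_n$ under consideration. By the choice of $D$ and $m$,
\begin{equation}\label{eq:M} M_n:=\nu_{t_n}/|\cB_n|\ge e^{40t_n/\kappa}. \end{equation}

\subsection{The entries stay small}

For a matrix $a$ let $\Xi(a)=\sum_y\|a_{\cdot y}\|_r^2$, with the diagonal entries omitted. Thus $\Xi_t=\Xi(S_t)$. Let $\Xi_t^{\rm u}$ and $\Xi_t^{\rm m}$ be the values of $\Xi$ on the unmarked and marked rows of $S_t$. Then $\Xi_t\le\Xi_t^{\rm u}+\Xi_t^{\rm m}$.

\begin{lemma}\label{l:spread}
For $t\ge t_0$ we have $\ov{\Xi_t}\le e^{(t-t_0)/4}\,\ov{\Xi_{t_0}}$ and $\ov{\Xi_t}\le2e^{-t/5}$. Between the markings at $t_n$ and $t_{n+1}$, we have $\ov{\Xi^{\rm m}_t}\le e^{-0.7(t-t_n)}\,\ov{\Xi_{t_n}}$.
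\end{lemma}

\begin{proof}
Let $a$ consist of a fixed set of rows. Closing $k$ deletes row and column $k$, and adds $wS_{ky}a_{\cdot k}$ to column $y$. By F2, the additions raise the mean of $\Xi(a)$ by at most $(r-1)\sum_yP_{ky}\|a_{\cdot k}\|_r^2$. Deleting the column lowers it by $\|a_{\cdot k}\|_r^2$. Together these give a drift of at most $4\theta\,\Xi(a)$.

If every row is deleted at rate at least $j$, concavity gives a further drift of at most $-j\,\Xi(a)/(1+\theta)$. So the growth rate of $\ov{\Xi(a)}$ is at most $1/4$ for $j=1$, and at most $-0.7$ for $j=2$.

By H\"older's inequality and \eqref{eq:unm}, $\Xi^{\rm u}_{t_n}\le3\tau_n|X_{t_n}|$. Hence, on $[t_n,t_{n+1}]$,
\[ \ov{\Xi_t}\le3\tau_ne^{(t-t_n)/4}+e^{-0.7(t-t_n)}\,\ov{\Xi_{t_n}}. \]
Induction gives $\ov{\Xi_{t_n}}\le e^{-t_n/5}$, and the remaining bound follows.
\end{proof}

\subsection{Comparison with the classical network}

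Fix $t'=t_i\le t$ and put $q=e^{t'-t}$. Here $Q,P,\pi,\cE$ refer to time $t'$, and $\cE_t$ to time $t$. For $A\subset X_t$, let $u_A(x)$ be the probability that the $Q$-chain started at $x\in X_{t'}$ first meets $X_t$ at a point of $A$. By Green's identity,
\begin{equation}\label{eq:green}
\cE(u_A)=\sum_{x\in A}\big(1-Qu_A(x)\big)=\sum_{x\in A}\pi_x\big(1-Pu_A(x)\big).
\end{equation}

\begin{lemma}\label{l:class}
{\rm(a)} There is a random $\cN\ge0$, with $\E\cN\le Ce^{-t'/20}\nu_{t'}$, such that every family of disjoint sets $A\subset X_t$ satisfies
\[ \sum_A\cE(u_A)\le\sum_A\cE_t(1_A)+\cN. \]
{\rm(b)} Let $Y\subset X_{t'}$ be determined just after the marking at $t'$. There is a random $\cN'\ge0$, with $\E\cN'\le Ce^{-t'/5}\nu_{t'}$, such that
\[ \sum_{Y\cap X_t}\psi^2\le q\sum_Y\psi^2+\cN' \]
whenever $\psi=\hat Qf-\pi F$, $|f|\le2$, $|F|\le1$, and $F$ is constant on the blocks of $\cB_i$.
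\end{lemma}

\begin{proof}
(a) Let $\mathsf M(f,f')=\sum_k2\Re(w_k\zeta_k(f,f'))$, summed over the closings in $(t',t]$ with $\pi_k>0$. In this part, $\zeta_k,\pi_k,\xi_k$ are evaluated just before $k$ is closed. Put $\cN=\sup_{|f|\le1}\mathsf M(f,f)$.

Extend $f=\sum\sigma_A1_A$ from $X_t$ to $X_{t'}$ backwards in time, setting $f_k=Pf(k)$ at each closing. By \eqref{eq:energy}, $\cE(f)\le\cE_t(f)+\cN$. The harmonic extension $\sum\sigma_Au_A$ has no larger energy. Averaging over the signs gives the inequality.

To bound $\E\cN$ we use Maurey's sampling device. Let $p=e^{-t'/10}$. Under $\mathbf p_f$, let $f',f''$ be independent functions with independent values, equal to $\pm1/p$ with probabilities $p(1\pm f_x)/2$ and to $0$ otherwise. Then $\mathsf M(f,f)=\int\mathsf M(f',f'')\,d\mathbf p_f$. The entropy of $\mathbf p_f$ relative to $\mathbf p_0$ is at most $2p|X_{t'}|$. Since $\|T\|\le1$, $\|u\|^2=\pi_k$ and $\max|u_x|^2\le\xi_k$, expanding the square gives
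\[ \int|\zeta_k(f',f'')|^2d\mathbf p_f\le\pi_k^2+3p^{-2}\pi_k\xi_k. \]

Let $\mathsf B=2\sum_k|\zeta_k|^2(|w_k|^2+\pi_k^{-1})$ and $Z=\int\exp(\sqrt p\,\mathsf M-p\mathsf B)\,d\mathbf p_0$. Applying $e^{x-x^2/2}\le1+x+x^2/2$ to each martingale increment, as in \cite{BT}, we obtain $\E Z\le1$. The variational formula for entropy gives, for all $|f|\le1$ at once,
\[ \sqrt p\,\mathsf M(f,f)\le\log Z+2p|X_{t'}|+2p\sum_k(\pi_k|w_k|^2+1)(1+3p^{-2}\xi_k). \]
By Lemma~\ref{l:spread}, $\E\sum_k\xi_k\le2\int_{t'}^t\E\,\Xi_s\,ds\le Cp^2\nu_{t'}$. Thus $\E\cN\le C\sqrt p\,\nu_{t'}$.

(b) The ports whose residual clock at time $t'$ exceeds $t-t'$ form a Bernoulli set of density $q$ containing $X_t$. Apply F4 and the bound
\[ \E_\sigma\sup_\psi\Big|\sum_{x\in Y}\sigma_x\psi(x)\Big|\le2\sum_y\|\hat Q_{\cdot y}\|_2+\sum_{B\in\cB_i}|B\cap Y|^{1/2}\le2\Xi_{t'}+(|X_{t'}||\cB_i|)^{1/2}. \]
Lemma~\ref{l:spread} and \eqref{eq:M} conclude the proof.
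\end{proof}

\subsection{Small sets expand}

At time $t$, choose a maximal disjoint family of sets $A\subset X_t$ with $|A|\le e^{10t}$ and $Q_t(A)>7\beta|A|$. Let $J_t$ be its union. By maximality,
\begin{equation}\label{eq:expand}
Q_t(A)\le7\beta|A|\qquad\text{if }A\subset X_t\setminus J_t,\ |A|\le e^{10t}.
\end{equation}

\begin{lemma}\label{l:dust}
For $t\ge2t_0$ we have $\ov{|J_t|}\le e^{-t/200}$.
\end{lemma}

\begin{proof}
Choose $t'=t_i$ with $t/60\le t-t'\le t/50$, and let $Q,R$ refer to time $t'$. By Lemma~\ref{l:class}(a) and \eqref{eq:green},
\[ 7\beta|J_t|\le\sum_A\sum_{x\in A}Qu_A(x)+\cN. \]
The ports marked by time $t'$ contribute at most $q\nu_t$ in the mean. For the other ports use \eqref{eq:unm} and the entrywise bound $QR=R-t_i^{-5}(1-R)\le2R$:
\[ Qu_A(x)\le6\beta+2\varrho_i\|u_A\|_1+|\hat Q(1-R)u_A(x)|. \]
The middle terms sum to at most $2\varrho_ie^{10t}|X_{t'}|$.

For the last terms, apply Lemma~\ref{l:class}(b) to $f=(1-R)\sum\sigma_Au_A$ and $F=0$, and average over the signs. We have $\|(1-R)u\|_2^2\le t^5\cE(u)$ and $\sum\cE(u_A)\le|X_t|$. By the Cauchy--Schwarz inequality, the last terms therefore sum to at most $|X_t|^{1/2}(qt^5|X_t|+\cN')^{1/2}$. Since $e^{-t/50}\le q\le e^{-t/60}$, we obtain $\beta\,\ov{|J_t|}\le Ct^{5/2}e^{-t/120}$.
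\end{proof}

\subsection{Two kinds of marks are rare}

Let $\varepsilon_n\nu_{t_n}$ be the mean number of ports that are first marked at $t_n$ and then have $Q_{xx}>\beta$.

\begin{lemma}\label{l:marks}
We have $\ov{\Xi_{t_n}}\le\tau_n/t_n$ for all $n$, and $\sum_n\varepsilon_n\le0.01$.
\end{lemma}

\begin{proof}
For $t_n\le3t_0$ the first bound follows from \eqref{eq:init} and Lemma~\ref{l:spread}. Assume it for some $t_n\ge2t_0$. On $[t_n,t_{n+1}]$, split the off-diagonal entries of the unmarked rows as $S=v+v'$, starting from $v'=0$. When $k$ is closed, add $wv_{xk}S_{ky}$ to $v_{xy}$ if $k,y\notin J_t$. All other increments go to $v'$. For distinct $k,y\notin J_t$, \eqref{eq:expand} gives $\pi_k\ge1/2$, $|w|\le4$ and $Q_{ky}\le7\beta$.

\smallskip\noindent\emph{The main part.} Let $\Phi=\sum|v_{xy}|^r$. Deletion of rows and columns gives a drift of at most $-2\Phi$. Fix a row $x$ and put $h_y=|v_{xy}|^2$. By Taylor's formula, the drift from the increments in this row is at most
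\[ C\sum_{k,y\notin J_t}\big(\hat Q_{ky}h_kh_y^\theta+\hat Q_{ky}^{1+\theta}h_k^{1+\theta}\big). \]
For any $L_0\ge1$,
\[ h_kh_y^\theta\le L_0^{-\theta}(h_k^{1+\theta}+h_y^{1+\theta})+L_0\min(h_k,h_y)^{1+\theta}. \]
The level sets of $h$ above $e^{-10t}\|h\|_1$ have at most $e^{10t}$ points. Integrating \eqref{eq:expand} over them gives
\[ \sum_{k,y\notin J_t}Q_{ky}\min(h_k,h_y)^{1+\theta}\le7\beta\sum_kh_k^{1+\theta}+e^{-t/2}\|h\|_1^{1+\theta}. \]
Closing $k$ raises the mean of $\|h\|_1^2=\|v_{x\cdot}\|_2^4$ by at most $Ch_k\|h\|_1$. So the mean of $\sum_x\|v_{x\cdot}\|_2^{r}$ is at most $Ce^{C\kappa t}\nu_t$. Choose $L_0$ large and then $\beta$ small. We obtain
\[ \frac d{dt}\ov\Phi\le-\frac34\ov\Phi+Ce^{(C\kappa-1/2)t}. \]
Initially $\ov\Phi\le(3\tau_n)^{1+\theta}$. For small $\kappa$, H\"older's inequality then yields
\[ \ov{\Xi(v)}\le\ov\Phi^{\,1/(1+\theta)}\le C\tau_ne^{-0.7(t-t_n)}. \]

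\smallskip\noindent\emph{The remainder.} Let $\omega_k=1$ on $J_t$, and $\omega_k=\sum_{y\in J_t}P_{ky}$ elsewhere. Then $\omega_k\le1$ and $\sum\omega_k\le3|J_t|$. By F2, the drift of $\Xi(v')$ is at most
\[ C\,\Xi(v')+C\sum_k\omega_k\|v_{\cdot k}\|_r^2\le C\,\Xi(v')+C|J_t|^{\theta/(1+\theta)}\Phi^{1/(1+\theta)}. \]
Lemma~\ref{l:dust} gives $\ov{\Xi(v')}\le C\tau_ne^{(C\kappa-1/4200)t_n}\le C\tau_ne^{-\kappa t_n}$, for a small absolute $\kappa$.

Adding the marked rows by Lemma~\ref{l:spread}, we get $\ov{\Xi_{t_{n+1}}}\le C\tau_ne^{-0.7\kappa t_n}\le\tau_{n+1}/t_{n+1}$. This proves the first bound.

\smallskip\noindent\emph{The diagonal.} Let $\Psi$ be the sum of $Q_{xx}$ over the unmarked open ports. Closing $k$ raises the mean of the remaining terms by at most $\sum_x\hat Q_{xk}^2/\pi_k\le\xi_k$. Thus $\frac d{dt}\ov\Psi\le2\,\ov{\Xi_t}$ between markings. At $t_n$, $\ov\Psi$ drops by at least $\beta\varepsilon_n$. Hence $\beta\sum\varepsilon_n\le2\delta+20e^{-t_0/5}$.
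\end{proof}

\section{The conducting core}\label{s:core}

From now on the constants may depend on $D$ and $K$. For a partition $\cP$ of $X_{t_n}$ put
\[ \maj_n(\cP)=\sum_{B\in\cB_n}\max_{A\in\cP}|A\cap B|,\qquad\gamma_n=\min_\cP\big(\maj_n(\cP)+K\cut(\cP)\big). \]
We shall prove by induction that
\begin{equation}\label{eq:ind} \ov{\gamma_n}\ge0.9. \end{equation}
In words, most ports of a block cannot be cheaply separated from each other. Fix $n$, and write $t=t_n$, $X=X_t$, $\nu=\nu_t$, $M=M_n$, $b=b_n$ and $q=e^{-\kappa t}$.

\subsection{Concentration}

For $\cS\subset\cB_n$ define
\[ Z_\cS=\min_\cP\Big(\sum_{B\in\cS}\big(\max_{A\in\cP}|A\cap B|-0.8M\big)_++K\cut(\cP)\Big). \]

\begin{lemma}\label{l:conc}
If $\delta$ is small enough, then $\E\max_\cS|Z_\cS-\E Z_\cS|\le2e^{-t}\nu$ for every $n$.
\end{lemma}

\begin{proof}
Symmetric stochastic matrices $F,\tilde F$ satisfy
\[ \sum_{x,y}|(F_{xy}-\varrho)_+-(\tilde F_{xy}-\varrho)_+|\le2\varrho^{-1}\|F-\tilde F\|_{\tr}. \]
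Indeed, the left side is bounded by the pairing of $F-\tilde F$ with a matrix of signs having at most $2/\varrho$ non-zero entries in each row and column. Use this with Lemma~\ref{l:lip}(b) and the resolvent identity for $R$. At time $t_i$ we obtain
\begin{equation}\label{eq:sc} \sum_x|\mathrm{sc}_x-\widetilde{\mathrm{sc}}_x|\le e^{13t_i}\|S-\tilde S\|_{\tr}. \end{equation}

The state of the process records, for each port, whether it is unmarked, marked, or closed with a given phase. Given the state before the marking at $t_i$, the state before the marking at $t_{i+1}$ has independent coordinates. By \eqref{eq:sc} and Lemma~\ref{l:lip}(a), two copies of this step can be coupled so that the mean Hamming distance grows by a factor at most $e^{14t_i}$.

By Lemma~\ref{l:lip}, $Z_\cS$ is $C$-Lipschitz in the final state. Its conditional mean given any earlier state is therefore $Ce^{14t/\kappa}$-Lipschitz. Condition on the auxiliary phases, and apply F3 to each of the $n$ steps. There are $2^{|\cB_n|}$ families $\cS$. By \eqref{eq:M}, the mean of the maximal deviation from the conditional mean is at most
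\[ Ce^{14t/\kappa}\big((n+1)|X_{t_0}||\cB_n|\big)^{1/2}\le e^{-2t}\nu. \]

In the same way, the auxiliary phases contribute at most $\sqrt{m'}e^{-2t}\nu$. This is at most $e^{-t}\nu$ except for finitely many $n$. For those $n$, couple the process with the one started from $S^\circ$. Consider the trace distance between the two matrices plus the number of ports of different status. By \eqref{eq:init}, \eqref{eq:sc} and Lemma~\ref{l:lip}(a),(c), its mean after $n$ steps is $o(1)|X_{t_0}|$ as $\delta\to0$, uniformly in $L$. The second process does not involve the auxiliary phases. So their contribution is again at most $e^{-t}\nu$ for small $\delta$.
\end{proof}

\subsection{Absence of cheap cuts}

A \emph{window} is a block of $\cB_n$, or its translate by $\ell_ne_i/2$ for some $i\le D$. A window is \emph{crowded} if one of its $2D$ halves contains more than $0.51M$ open ports. It is \emph{bad} for $\cP$ if it is crowded, or if no class of $\cP$ has more than $0.8M$ ports in it. Any other window has a unique such class, its \emph{leading} class.

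\begin{lemma}\label{l:bad}
Assume \eqref{eq:ind}. There is a random $\cN_1\ge0$, with $\E\cN_1\le Ce^{-t}\nu$, such that for every $\cP$
\[ \sum_{B\ {\rm bad}}(M+|B\cap X|)\le C\cut(\cP)+\cN_1. \]
\end{lemma}

\begin{proof}
Taking common refinements shows that $Z_\cS$ is subadditive in $\cS$. Its mean is translation invariant and at most $M|\cS|$. By \eqref{eq:ind}, $\E Z_{\cB_n}\ge0.1\nu$.

If $\cS$ has density $\iota>0$, then some $\lceil3/\iota\rceil$ of its translates cover all but a fraction $e^{-3}<0.05$ of $\cB_n$, as one sees by choosing them at random. Hence $0.1\nu\le(4/\iota)\E Z_\cS+0.05\nu$, that is, $\E Z_\cS\ge M|\cS|/80$.

Let $\cS$ consist of the blocks in which no class of $\cP$ exceeds $0.8M$. Then $Z_\cS\le K\cut(\cP)$, so Lemma~\ref{l:conc} bounds $M|\cS|$ as required. The shifted grids have the same law.

Finally, $X$ lies in a Bernoulli set with mean $M$ per window. By Chebyshev's inequality, the crowded windows contribute at most $CM^{-1/2}\nu$ in the mean.
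\end{proof}

\begin{lemma}\label{l:core}
Assume \eqref{eq:ind}. Just after the marking at $t$ one can choose a set $Y$ of unmarked ports with
\begin{equation}\label{eq:Y} \ov{|Y|}\ge\ov{\gamma_n}-\varepsilon_n-C/t, \end{equation}
and a random $\cN_2\ge0$ with $\E\cN_2\le Cq^{1/8}\nu$, such that for all $E\subset X$
\begin{equation}\label{eq:iso}
\sum_{B\in\cB_{n+1}}\min\big(|Y\cap B\cap E|,|(Y\cap B)\setminus E|\big)\le Cq^{-1/4}\cE(1_E)+\cN_2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cP^*$ minimise $\maj_n+q^{-1/4}\cut$. Comparison with the trivial partition gives $\cut(\cP^*)\le q^{1/4}|X|$. In each block of $\cB_n$ take the ports of a most numerous class of $\cP^*$, and let $Y^*$ be the union of these sets. Let $Y$ be the unmarked part of $Y^*$.

For a refinement $\cP$ of $\cP^*$, let $Y(\cP)$ consist of the ports that lie in a block which is not bad and belong to its leading class. Then $Y(\cP)\subset Y^*$, and by Lemma~\ref{l:bad}
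\begin{equation}\label{eq:YP} |Y(\cP)|\ge\maj_n(\cP)-C\cut(\cP)-\cN_1. \end{equation}

\smallskip\noindent\emph{Proof of \eqref{eq:iso}.} Let $\cP$ be the refinement of $\cP^*$ by $E$. By minimality, $\maj_n(\cP)\ge|Y^*|-2q^{-1/4}\cE(1_E)$.

If two adjacent blocks have different leading classes, each of these classes has more than $0.29M$ ports in the window between them. That window is then bad. In a labelled grid $\{1,\dots,b\}^D$, the number of points not carrying the most frequent label is at most $b$ times the number of adjacent pairs with different labels. (Join two random points by a coordinate path.)

So, after discarding $Cb$ blocks per bad window, each $B\in\cB_{n+1}$ has a single leading class. This class lies in $E$ or in $E^c$. The left side of \eqref{eq:iso} is therefore at most
\[ |Y^*\setminus Y(\cP)|+Cb\big(\cut(\cP)+\cN_1\big). \]
Now use \eqref{eq:YP}, $b\le2q^{-1/8}$ and $\cut(\cP)\le q^{1/4}|X|+2\cE(1_E)$.

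\smallskip\noindent\emph{Proof of \eqref{eq:Y}.} For $z\in X$ let $h=R\delta_z$, $\chi=\log_+(h/\varrho_n)$ and $f^z=(h-\varrho_n)_+$. Since $t^5(1-Q)h=\delta_z-h$, we have $\langle\chi,(1-Q)h\rangle\le12t^{-4}$. Moreover,
\[ |f^z_x-f^z_y|^2\le(h_x+h_y)(h_x-h_y)(\chi_x-\chi_y). \]
By the Cauchy--Schwarz inequality, $\sum_{x,y}Q_{xy}|f^z_x-f^z_y|\le7t^{-2}$.

Take a Poisson process of pairs $(z,a)\in X\times(\varrho_n,1)$ with intensity $t\,da$. Let $\cP$ be the refinement of $\cP^*$ by all the sets $\{R\delta_z>a\}$. This adds at most $7|X|/t$ to the mean cut. A port $x$ lies in one of these sets with probability $1-e^{-t\varphi_x}$. In that case $x\notin Y(\cP)$, since the sets have fewer than $1/\varrho_n<0.8M$ points. By \eqref{eq:YP} and the definition of $\gamma_n$,
\[ \E|\{x\in Y^*:\varphi_x\le\beta\}|\ge\E\gamma_n-C\nu/t. \]

A marked port with $\varphi_x\le\beta$ was marked earlier, or has $\xi_x>\tau_n$, or is counted in $\varepsilon_n$. The mean number of ports of the first kind is at most $e^{-\kappa t_{n-1}}\nu$. Lemma~\ref{l:marks} bounds the second kind by $\nu/t$.
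\end{proof}

\subsection{The induction}

\begin{lemma}\label{l:step}
If \eqref{eq:ind} holds, then $\ov{\gamma_{n+1}}\ge\ov{\gamma_n}-\varepsilon_n-C/t_n$.
\end{lemma}

\begin{proof}
Let $X'=X_{t_{n+1}}$ and $Y'=Y\cap X'$, so that $\E|Y'|=q\E|Y|$. We apply Lemma~\ref{l:class} between $t_n$ and $t_{n+1}$. Given a partition $\cP$ of $X'$, put $u=\sum_{A\in\cP}\sigma_Au_A$. Then $|u|\le1$ and $\cE(u)\le2|X'|$.

On each $B\in\cB_{n+1}$, let $F$ be a median of $u$ on $Y\cap B$. Integrating \eqref{eq:iso} over the level sets of $u$ gives
\[ \sum_Y|u-F|\le Cq^{-1/4}(|X||X'|)^{1/2}+2\cN_2. \]
Also $\sum\pi_x(u-Pu)^2(x)\le2\cE(u)$, and $\pi\ge1/2$ on $Y$. By Lemma~\ref{l:class}(b),
\[ \sum_{Y'}(Pu-F)^2\le\cN_3,\qquad\E\cN_3\le Cq^{9/8}\nu, \]
where $\cN_3$ depends neither on $\cP$ nor on the signs.

Let $p_{A,B}$ be the average of $Pu_A$ over $Y'\cap B$. Replace $F$ by the average of $Pu$, which only decreases the sum, and then average over the signs:
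\[ \sum_B\sum_{x\in Y'\cap B}\sum_A\big(Pu_A(x)-p_{A,B}\big)^2\le\cN_3. \]
In each $B$, at most one class has $p_{A,B}>1/2$. Suppose $x\in Y'\cap B$ belongs to a class $A$ with $p_{A,B}\le1/2$. If $Pu_A(x)>3/4$, then $x$ contributes at least $1/16$ to the last sum. Otherwise it contributes at least $1/8$ to \eqref{eq:green}. By Lemma~\ref{l:class}(a),
\[ \maj_{n+1}(\cP)\ge|Y'|-16\cN_3-8\big(\cut(\cP)+\cN\big). \]
For $K\ge8$, the claim follows from \eqref{eq:Y}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:net}]
Join two independent uniform ports of $B\in\cB_0$ by a chain of at most $D+2$ steps within $B$. Each step goes between distinct faces of a cell, and the intermediate ports are uniform on their walls. The endpoints are separated by $\cP$ with probability at least $1-\max_A|A\cap B|/M_0$. By \eqref{eq:flat} and a union bound, $|X_{t_0}|-\maj_0(\cP)$ is at most $K/2$ times the cut for $S^\circ$, for some $K=K(D)\ge8$.

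That cut is at most $2\cut(\cP)+2\|S_{t_0}-S^\circ\|_{\rm HS}^2$. By \eqref{eq:init}, $\ov{\gamma_0}\ge1-2K\delta\ge0.99$. For large $t_0$ we have $\sum_nC/t_n\le0.01$. Lemmas~\ref{l:marks} and \ref{l:step} now give \eqref{eq:ind} for all $n$. By \eqref{eq:Y} and \eqref{eq:unm},
\begin{equation}\label{eq:pi} \E\sum_{x\in X_{t_n}}\pi_x\ge0.4\,\nu_{t_n}. \end{equation}

Let $s_x$ be the unimodular number obtained by closing all the ports except $x$. Let $s_x^\rho$ be the diagonal entry defining $\pi_x^\rho$. By \eqref{eq:close}, $s_x^\rho$ is a conditional mean of $s_x$, so $\E\pi_x^\rho=\E|s_x-s_x^\rho|^2$. Likewise, for $x\in X_{t_n}$, $\pi_x$ is the conditional variance of $s_x$ given the clocks and the history up to $t_n$.

Let $p=e^{t_0-t_n}$. Consider the event that $x$ is the only main port within distance $\rho$ whose clock exceeds $t_n-t_0$. It has probability at most $p$ and is independent of the phases. On this event, $s_x^\rho$ is known at time $t_n$. Hence
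\[ \E\,\pi_x1_{x\in X_{t_n}}\le p\,\E\pi_x^\rho+C(\rho,d,m)\,p^2. \]
Sum over $x$, compare with \eqref{eq:pi}, and take $n$ large.
\end{proof}

\section{Delocalisation}\label{s:deloc}

\subsection{Construction of the operator}

Take $D,m$ from Proposition~\ref{p:net}, and let $N=4Dm$ and $d\ge D+\binom N2$. For a large $\ell$ put
\[ \Box=\{1,\dots,\ell\}^d,\qquad\Gamma^c=\Box+\big((\ell+1)\Z^D\times(\ell+2)\Z^{d-D}\big). \]
The set $\Gamma$ contains two adjacent coordinate hyperplanes. A solution of $H(0)\psi=\lambda\psi$ which vanishes on both of them vanishes identically. This proves item 1 of Theorem~\ref{thm:deloc}.

On each of the $2D$ faces of $\Box$ normal to $e_1,\dots,e_D$ choose $2m$ \emph{terminals}, in matching positions on opposite faces. Place them in the slice $x_{D+1}=\dots=x_d=\lfloor\ell/2\rfloor$, at distance at least $10$ from each other and from the other faces. The sites of $\Gamma$ adjacent to the terminals and their translates are the main ports, arranged as in Section~\ref{s:net}. The other sites of $\Gamma$ are the auxiliary ports. This fixes $m'$, and hence $\delta$.

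\begin{lemma}\label{l:real}
Let $E\subset\R^N$ be the kernel of a real symmetric matrix $A_0$ with non-zero off-diagonal entries, and let $\epsilon>0$. There are a potential $V_0$ on $\Box$ and an isomorphism $e\mapsto\psi_e$ from $E$ onto $\ker H(0)|_\Box$ with the following property. On the boundary sites of $\Box$, the function $\psi_e$ is within $\epsilon\|e\|$ in $\ell^2$ of the function equal to $e$ on the terminals and to $0$ elsewhere.
\end{lemma}

\begin{proof}
We prescribe the diagonal entries of $H(0)$. The site two steps inwards from a terminal is its \emph{hub}. Put the entry $0$ at the terminal and at the site in between.

Assign to each pair of hubs its own direction $e_j$, $j>D$. Join the pair by a \emph{wire}: two steps along $e_j$, a shortest path parallel to the slice, and two steps back. These paths form an induced subgraph of $\Z^d$, which meets the boundary of $\Box$ only at the terminals.

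First restrict $H(0)$ to this subgraph, and take the Schur complement onto the hubs. The two sites attached to a hub contribute nothing to it. They force $\psi(\text{terminal})=-\psi(\text{hub})$.

On a wire with $n$ interior sites put the entries $a,2,\dots,2$. The wire contributes $-1/(an-n+1)$ to the off-diagonal entry between its hubs. This can be any non-zero number. The diagonal is adjusted at the hubs. So every symmetric $A$ in a small closed ball about $A_0$ is the Schur complement for a potential depending continuously on $A$.

Now put a large entry $h$ at all the remaining sites of $\Box$. The Schur complement becomes $F_h(A)$, where $F_h(A)\to A$ uniformly on the ball as $h\to\infty$. Brouwer's theorem, applied to $A\mapsto A_0+A-F_h(A)$, gives $A$ with $F_h(A)=A_0$. Let $\psi_e$ be the element of the kernel with hub values $-e$. Its boundary values converge as required when $h\to\infty$.
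\end{proof}

Let $W=\bigoplus_aW_a$, and let $E^\circ\subset\R^N$ be the range of the projection $\frac12W(1+O\otimes1)W^\top$. The copies of $E^\circ$ in different cells are mutually orthogonal subspaces of $\ell^2(\Gamma)$. If $\Pi^\circ$ projects onto their sum, then $2\Pi^\circ-1$ equals $S^\circ$ on the main ports.

Choose a generic subspace $E$ close to $E^\circ$. The projection $A_0$ onto $E^\perp$ has no zero entries. Take $V_0$ from Lemma~\ref{l:real}, extended periodically, with $V_0=0$ on $\Gamma$.

Let $B$ be the restriction of $1_\Gamma H(0)$ to $\ker H_\Gamma$. In the coordinates $e$, the map $-B$ is close in norm to the isometric inclusion of $\bigoplus E^\circ$. So $B$ is bounded below, and we can arrange that the projection $\Pi$ onto its range is within $\delta/4$ of $\Pi^\circ$. This holds on $\Z^d$ and, uniformly, on all large tori of cells.

\subsection{The Green function}

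\begin{proof}[Proof of Theorem~\ref{thm:deloc}]
For real $\lambda$, the operator $H(0)-\lambda-ig1_\Gamma$ is invertible. Indeed, a null vector of a Floquet fibre vanishes on $\Gamma$, and hence everywhere by item 1. Define on $\ell^2(\Gamma)$
\[ S=1+2ig\,1_\Gamma\big(H(0)-\lambda-ig1_\Gamma\big)^{-1}1_\Gamma. \]
It is symmetric, and unitary by the resolvent identity. For small $\lambda\ne0$, the Schur complement formula gives
\[ S=1+2i\Big(\frac{BB^*}{g\lambda}+O(1/g)-i\Big)^{-1}=2\Pi-1+O(1/g+g|\lambda|). \]
The last estimate extends to $\lambda=0$ by continuity. So Proposition~\ref{p:net} applies on the tori for $g\ge g_0$ and $|\lambda|\le c/g$.

By the rank one perturbation formula, replacing $-ig$ at $k\in\Gamma$ by $gV(k)$ is the operation \eqref{eq:close}, with $z=(V(k)+i)/(V(k)-i)$. This phase is uniform, since $V(k)$ is Cauchy.

Fix a main port $x$. Let $\mathcal F_\rho$ be generated by the values of $V$ at the ports closed in the definition of $\pi_x^\rho$. Let $G_z^\rho$ be the resolvent on $\Z^d$ with $V$ replaced by $-i$ at all the other sites of $\Gamma$. Almost surely, $G^\rho_{\lambda+i\epsilon}$ converges as $\epsilon\to0$, because a non-zero polynomial in finitely many phases almost never vanishes. The entries of $S$ on the tori converge to those on $\Z^d$, being Riemann sums. Moreover, $\E\pi_x^\rho$ is non-increasing in $\rho$. Therefore, for some main port $x$ and all $\rho$,
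\begin{equation}\label{eq:escape}
\E\pi_x^\rho\ge\frac14,\qquad\pi_x^\rho=1-|1+2igG_\lambda^\rho(x,x)|^2=\sum_{y\ne x\ {\rm open}}|2gG_\lambda^\rho(x,y)|^2.
\end{equation}

For $\Im z>0$, $G_z(x,y)$ is a bounded analytic function of each $V(k)$ in the lower half-plane. The Cauchy law is the harmonic measure at $-i$. Integrating one variable at a time, and using strong resolvent convergence, we obtain
\[ G_z^\rho(x,y)=\E[G_z(x,y)\mid\mathcal F_\rho],\qquad|G_z^\rho(x,y)|^s\le\E[|G_z(x,y)|^s\mid\mathcal F_\rho]. \]
The terms of the sum in \eqref{eq:escape} are at most $1$. If \eqref{eq:fm} held, Fatou's lemma would give $\E\pi_x^\rho\le Ce^{-c\rho}$. This contradicts \eqref{eq:escape} and proves item 2.

For item 3, write $G_z(x,x)=(gV(x)-\Sigma(z))^{-1}$, where $\Sigma$ is a Herglotz function independent of $V(x)$. The function $\sigma=(\Sigma-ig)/(\Sigma+ig)$ is bounded by $1$, and
\[ \E[\sigma(z)\mid\mathcal F_\rho]=1+2igG_z^\rho(x,x). \]
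For almost every $\lambda$, the limit $\sigma(\lambda+i0)$ exists almost surely for all $x$. For such $\lambda\in[-c/g,c/g]$, martingale convergence and \eqref{eq:escape} give $\E|\sigma(\lambda+i0)|^2\le3/4$ for some $x$. Thus $\Im G_{\lambda+i0}(x,x)\in(0,\infty)$ with positive probability. By ergodicity, almost surely this happens at some site.

By Fubini's theorem, almost surely, for almost every $\lambda\in[-c/g,c/g]$, the spectral measure of some $\delta_x$ has positive absolutely continuous density at $\lambda$. This proves item 3.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~Schenker, G.~Stolz, Moment analysis for localization in random Schr\"odinger operators, Invent.\ Math.\ 163 (2006).
\bibitem{AM} M.~Aizenman, S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm.\ Math.\ Phys.\ 157 (1993).
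\bibitem{BCL} K.~Ball, E.~Carlen, E.~Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent.\ Math.\ 115 (1994).
\bibitem{BT} B.~Bercu, A.~Touati, Exponential inequalities for self-normalized martingales with applications, Ann.\ Appl.\ Probab.\ 18 (2008).
\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{CCKS} A.~R.~Calderbank, P.~J.~Cameron, W.~M.~Kantor, J.~J.~Seidel, $\Z_4$-Kerdock codes, orthogonal spreads, and extremal Euclidean line-sets, Proc.\ London Math.\ Soc.\ 75 (1997).
\bibitem{EK} A.~Elgart, A.~Klein, Ground state energy of trimmed discrete Schr\"odinger operators and localization for trimmed Anderson models, J.\ Spectr.\ Theory 4 (2014).
\bibitem{ES} A.~Elgart, S.~Sodin, The trimmed Anderson model at strong disorder: localisation and its breakup, J.\ Spectr.\ Theory 7 (2017), 87--110; numbering as in arXiv:1409.8009.
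\bibitem{FS} J.~Fr\"ohlich, T.~Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Comm.\ Math.\ Phys.\ 88 (1983).
\bibitem{HKK} P.~D.~Hislop, W.~Kirsch, M.~Krishna, Eigenfunctions and quantum transport with applications to trimmed Schr\"odinger operators, arXiv:2401.07262.
\bibitem{KK} W.~Kirsch, M.~Krishna, Localisation and delocalisation for a simple quantum wave guide with randomness, Ann.\ Henri Poincar\'e (2022); arXiv:2006.13686.
\bibitem{KS} R.~Kyng, S.~Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, FOCS 2016.
\bibitem{Ll} P.~Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, J.\ Phys.\ C 2 (1969).
\bibitem{O1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint, 2026, github.com/openai/math.
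\bibitem{O2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint, 2026, github.com/openai/math.
\bibitem{Pa} R.~E.~A.~C.~Paley, On orthogonal matrices, J.\ Math.\ and Phys.\ 12 (1933).
\bibitem{RM} C.~Rojas-Molina, The Anderson model with missing sites, Oper.\ Matrices 8 (2014).
\end{thebibliography}
\end{document}
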